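\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

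\title[An irrational fourfold with a Lefschetz motive]{An irrational fourfold with a full exceptional collection and a Lefschetz motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective complex fourfolds which have a full exceptional collection
and whose integral Chow motive is of Lefschetz type, but which are not rational,
and not even birational to conic bundles.
Thus Orlov's rationality conjecture cannot be repaired by excluding torsion,
which is the source of irrationality in the recent counterexamples of Lin, Zhang, and Zhang.
The fourfolds are fibered in del Pezzo surfaces of degree six.
We also show that the integral motive of a fourfold with a full exceptional collection is of Lefschetz type
as soon as its group of zero-cycles is universally trivial.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

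Consider the following properties of a smooth projective complex variety $X$:
\begin{enumerate}
\item[(E)] the bounded derived category $\bD(X)$ has a full exceptional collection;
\item[(L)] the integral Chow motive of $X$ is of {\sf Lefschetz type}, i.e., is a direct sum of powers of the Lefschetz motive;
\item[(R)] $X$ is rational.
\end{enumerate}
In~\cite{Kuz18} Kuznetsov showed that smooth linear sections of the spinor tenfold of dimension at least~5 have all three.
Each required a separate argument, and he pointed out that it was unknown whether (E) implies (L), and whether (E) implies (R).
The second implication is a conjecture of Orlov. The first holds in dimension at most~3 by~\cite{Gor}.

Recently Lin, Zhang, and Zhang~\cite{LZZ} disproved both implications.
They found fourfolds with a full exceptional collection and with Brauer group $\ZZ/2$.
In their examples (L) and (R) fail for the same reason: there is a torsion class in cohomology which $K$-theory does not detect.
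This leaves open the possibility that torsion is all that an exceptional collection misses, so that (E) and (L) together imply (R).
The Artin--Mumford invariant, unramified cohomology, and the decomposition of the diagonal cannot refute this statement,
since all these obstructions vanish under~(L).

The goal of this paper is to show that the statement is nevertheless false.

\subsection{Results}

Let $S$ be the del Pezzo surface of degree~6. It carries an action of the group $G = \fA_4 \times \fS_3$.
The same group acts on $\P^1 \times \P^1$; let $x$ and $y$ be coordinates on the quotients of the two factors.
For a positive integer $m$ divisible by~6 we consider the cyclic covering $Y_m$ of $\P^1 \times \P^1$ given by
\begin{equation*}
z^{m^2+1} = xy^m,
\end{equation*}
and construct an explicit resolution $X_m$ of the quotient $(Y_m \times S)/G$.

Our main result (Theorem~\ref{theorem:main}) is that \emph{for all sufficiently large $m$ the fourfold $X_m$ has a full exceptional collection,
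its integral Chow motive is of Lefschetz type, and it is not rational}.
In fact, it is not birational to a conic bundle over any threefold.

The exceptional collection exists for every $m$ (Theorem~\ref{theorem:collection}).
For the motive we show that $X_m$ is dominated by stably rational varieties with degrees~2 and~3 (Proposition~\ref{proposition:coverings}),
so its group of zero-cycles is universally trivial.
We then prove that for any fourfold satisfying (E) this is enough for~(L) (Theorem~\ref{theorem:motive}).
Irrationality (Theorem~\ref{theorem:conic}) is proved by the minimal model program.

\subsection{Sextic del Pezzo fibrations}

Let us explain the idea. The fourfold $X_m$ is fibered over a toric surface $B$, and its generic fiber is a form of $S$.
The derived category of such a form has two nontrivial components~\cite{Blu,Kuz21}.
One is given by a Brauer class of order~2 on a cubic covering of the base, the other by a class of order~3 on a quadratic covering.
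No component involves both classes.

In our example the classes ramify, inside the torus of $B$, over the curves $\Delta_1 = \{x = 1\}$ and $\Delta_2 = \{y = 1\}$ respectively.
Each curve alone is very simple: it is a one-dimensional subtorus.
The exceptional collection and the zero-cycles only involve one curve at a time.
Birational geometry, however, involves their union, and
\begin{equation*}
|mK_B + 2(\Delta_1 + \Delta_2)| \ne \varnothing.
\end{equation*}
So for large $m$ the discriminant is very large compared to the canonical class.

The irrationality argument is modeled on Sarkisov's theorem on conic bundles~\cite{Sar},
which he used to produce irrational threefolds with $H^3(X,\ZZ) = 0$.
We replace his explicit estimates by the canonical bundle formula and Birkar's boundedness theorem~\cite{Bir}.
The rigidity of the generic fiber that we need is classical, see~\cite{KY} for a recent account.
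Passing from an equivariant exceptional collection to a resolution of the quotient is also the strategy of~\cite{LZZ};
here the stabilizers are larger, and we use Kawamata's method~\cite{Kaw}.
Two other recent results should be mentioned: there are irrational cubic fourfolds with a geometric K3 category~\cite{OAI},
and there is a sevenfold with unirational parametrizations of coprime degrees which is not $\AA^1$-connected~\cite{A1}.

\subsection{Further questions}

Our lower bound for $m$ is not effective, and we do not know whether $X_m$ is stably rational.
The construction does not decide Orlov's conjecture for threefolds.
Nor does it decide the two versions proposed in~\cite{LZZ}:
that (E) implies rationality for Fano varieties, and rational connectedness in general.

\subsection{Structure of the paper}

In Section~\ref{section:preliminaries} we collect some facts about stacks and fibrations.
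In Section~\ref{section:construction} we describe the action of $G$.
In Section~\ref{section:collection} we construct $X_m$ and its exceptional collection.
In Section~\ref{section:motive} we compute the motive, and in Section~\ref{section:irrationality} we prove irrationality.

\subsection{Conventions}

We work over $\CC$, and $\omega$ is a primitive cube root of unity.
An {\sf orbifold} is a smooth proper Deligne--Mumford stack with trivial generic stabilizer and projective coarse space.
A smooth proper Deligne--Mumford stack is called {\sf good} if its derived category has a full exceptional collection.
A variety is {\sf birational to a conic bundle} if it has a dominant rational map whose general fiber is a rational curve.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Exceptional collections on stacks}

If $\mu_n$ is a central subgroup of the inertia of a stack $\cZ$, then $\bD(\cZ)$ is an orthogonal sum of $n$ subcategories, indexed by the weights of $\mu_n$.
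The summand of weight zero is the derived category of the rigidification.
An exceptional object lies in one summand, so a full exceptional collection in $\bD(\cZ)$ gives one in each summand.

\begin{lemma}
\label{lemma:good}
A stack $\cZ$ is good in each of the following cases.
\begin{enumerate}
\item $\cZ = [W/H]$, where a finite group $H$ acts on a smooth projective variety $W$, not necessarily faithfully,
and $W$ has a full exceptional collection made of blocks of mutually orthogonal objects, each block being permuted by $H$.
\item $\cZ$ is a $\mu_n$-gerbe over an orbifold curve with rational coarse space.
\item $\cZ$ is a weighted projective bundle over a good stack.
\item $\cZ$ is a root stack over a good stack along a smooth divisor which is good.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Elagin's theorem~\cite{Ela}.
In case (2), by Tsen's theorem there is a coherent sheaf of rank one and weight one on $\cZ$. Its double dual is a line bundle.
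Hence each summand of $\bD(\cZ)$ is equivalent to the derived category of the orbifold curve, which is good by~\cite{GL}.
In case (3) the derived category has the usual semiorthogonal decomposition into copies of that of the base.
In case (4) it has a decomposition into the category of the base and copies of that of the divisor~\cite{BLS}.
\end{proof}

\subsection{Weighted blowups}

Let $\cX$ be a 4-dimensional orbifold whose stabilizers are cyclic of order dividing~6.
Let $r \in \{2,3\}$, and let $\cZ$ be a connected component of the locus of points whose stabilizer has order divisible by $r$. It is smooth.
Assume that the subgroups of order $r$ in the stabilizers along $\cZ$ are identified with $\mu_r$,
and that the weights $a_1,\dots,a_c \in \{1,\dots,r-1\}$ of $\mu_r$ on the conormal bundle satisfy
\begin{equation}
\label{eq:weights}
a := a_1 + \dots + a_c \ge r, \qquad \min a_i = 1.
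\end{equation}
For $r = 2$ this just means $c \ge 2$.

\'Etale locally over the coarse space we have $\cX = [\AA^c \times \AA^{4-c}/(\mu_r \times H)]$, where the order of $H$ is prime to $r$
and the coordinates $x_1,\dots,x_c$ on $\AA^c$ are eigenfunctions of weights $a_i$.
An eigenfunction of weight $j \in \{1,\dots,r-1\}$ has weighted order at least $j$ along $\cZ$.
So the filtration by weighted order does not depend on the coordinates, and it defines a weighted blowup $p \colon \widetilde\cX \to \cX$.
Locally, $p$ is given by $x_i = \xi_i t^{a_i}$, and
\begin{equation*}
\widetilde\cX = [(\AA^c_\xi \setminus 0) \times \AA^1_t \times \AA^{4-c}/(\Gm \times \mu_r \times H)].
\end{equation*}
Here $\Gm$ acts with weights $a_i$ on $\xi_i$ and $-1$ on $t$, and $\mu_r \times H$ acts on $\xi_i$ as on $x_i$.
The antidiagonal subgroup $\mu_r \subset \Gm \times \mu_r$ acts by reflections in $\{t = 0\}$.
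Dividing by it and setting $e = t^r$, we obtain
\begin{equation}
\label{eq:local}
\cX' = [(\AA^c_\xi \setminus 0) \times \AA^1_e \times \AA^{4-c}/(\Gm \times H)].
\end{equation}
These reflections form the only subgroup of order $r$ in the stabilizers along the exceptional divisor.
Thus the construction is canonical, and the local models glue to an orbifold $\cX'$.
The map $q \colon \widetilde\cX \to \cX'$ is the $r$-th root stack along $E = \{e = 0\}$.
We call $\cX'$ the {\sf modification} of $\cX$ along $\cZ$.

The next result is a case of Kawamata's theorem on toroidal contractions~\cite{Kaw}, see also~\cite{KPS}.
We include a proof in the form that we need.

\begin{lemma}
\label{lemma:modification}
The category $\bD(\cX')$ has a semiorthogonal decomposition into $\bD(\cX)$ and $a - r$ direct summands of $\bD(\cZ)$.
In particular, if $\cX$ and $\cZ$ are good, so is $\cX'$.
\end{lemma}

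\begin{proof}
Set $\Phi = q_*p^*$, and let $\pi$ be the projection of the exceptional divisor of $p$ to $\cZ$.
For $k \in \ZZ$ let $\bD(\cZ)_k$ be the summand of $\bD(\cZ)$ formed by objects $F$ such that $\pi^*F \otimes \cO(k)$ descends to $E$.
Let $\Psi_k(F)$ be the pushforward of the descended object to $\cX'$.
We claim that these functors are fully faithful and
\begin{equation*}
\bD(\cX') = \langle \Psi_{r-a}(\bD(\cZ)_{r-a}), \dots, \Psi_{-1}(\bD(\cZ)_{-1}), \Phi(\bD(\cX)) \rangle.
\end{equation*}
The functors and their adjoints commute with \'etale base change over the coarse space of $\cX$, so we may work in the local model.
We omit twists by characters of $H$ from the notation.

Let $\Lambda$ be the polynomial ring in $\xi_i$, $e$, and the coordinates of $\AA^{4-c}$, graded by the $\Gm$-weight; thus $\deg e = -r$.
Then $H^0(\cO(k)) = \Lambda_k$, and $\cO(k)$ has no higher cohomology for $k > -a$.
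The functor $\Phi$ takes the $r$ characters of $\mu_r$, which generate $\bD(\cX)$, to $\cO,\dots,\cO(r-1)$.
For $|k| < r$, multiplication by $t^k$ identifies $\Lambda_k$ with the space of functions on $\AA^4$ of $\mu_r$-weight $k$.
As $a \ge r$, this shows that $\Phi$ is fully faithful.

The functor $\Psi_k$ takes the generator of $\bD(\cZ)_k$ to $\cO_E(k)$, and we have an exact sequence
\begin{equation*}
0 \to \cO(k+r) \to \cO(k) \to \cO_E(k) \to 0.
\end{equation*}
Since $\cO_E(j)$ is acyclic for $-a < j < 0$, for $r - a \le k \le k' \le -1$ and $0 \le j < r$ we obtain
\begin{equation*}
\Ext^\bullet(\cO(j),\cO_E(k)) = 0,
\qquad
\Ext^\bullet(\cO_E(k'),\cO_E(k)) = H^\bullet(E,\cO_E(k-k')).
\end{equation*}
This gives semiorthogonality and full faithfulness of $\Psi_k$.
By the same sequence our objects generate $\cO(r-a),\dots,\cO(r-1)$.
By the Koszul complex of $\xi_1,\dots,\xi_c$, these $a$ consecutive line bundles generate $\bD(\cX')$.
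\end{proof}

\subsection{Fibrations}

We will use two results on pairs. The first is the canonical bundle formula.

\begin{theorem}[{\cite[Theorem~0.2]{Amb}, \cite[Section~8.3]{Kol}}]
\label{theorem:cbf}
Let $(W,\Theta)$ be a projective klt pair with an effective $\QQ$-divisor $\Theta$, and let $f \colon W \to B$ be a contraction with $K_W + \Theta \sim_\QQ f^*L$.
Then $L \sim_\QQ K_B + D + J$, where
\begin{itemize}
\item the coefficient in $D$ of a prime divisor $P$ is $1 - t_P \in [0,1)$, with $t_P$ the log canonical threshold of $f^*P$ over the generic point of $P$;
\item $J$ is the trace of a b-divisor which, up to $\QQ$-linear equivalence, depends only on the crepant birational class of the generic fiber,
and is the pullback of a nef $\QQ$-divisor on some smooth model of $B$.
\end{itemize}
\end{theorem}

The second is a special case of Birkar's theorem.

\begin{theorem}[{\cite[Theorem~1.2]{Bir}}]
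\label{theorem:birkar}
Fix a number $c$. Consider projective $\frac12$-lc threefold pairs $(W,\Theta)$ with a contraction $f \colon W \to C$ to a smooth curve of genus at most $c$,
such that $\Theta$ is big over $C$ and $K_W + \Theta \sim_\QQ f^*L$ with $\deg L \le c$.
Then the threefolds $W$ form a bounded family.
\end{theorem}

In particular, such $W$ have resolutions of bounded Picard number.
By Zariski's lemma, the number of reducible fibers of $f$ is then bounded in terms of $c$.

\section{The group action}
\label{section:construction}

\subsection{The sextic del Pezzo surface}

Let $T = \{(s_1,s_2,s_3) \in \Gm^3 \mid s_1s_2s_3 = 1\}$, and let $S$ be its closure in $(\P^1)^3$.
The complement $S \setminus T$ is a hexagon of lines.
Let $\sigma$ be the cyclic permutation of the coordinates, $\tau$ the inversion of $T$,
$V \subset T$ the 2-torsion subgroup, and $u = (\omega,\omega,\omega) \in T$. Set
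\begin{equation*}
G = \langle V,\sigma \rangle \times \langle u,\tau \rangle \cong \fA_4 \times \fS_3,
\qquad
A = G \cap T = V \times \langle u \rangle.
\end{equation*}
We also need the subgroups
\begin{equation*}
H_2 = \fA_4 \times \langle u \rangle, \qquad H_3 = V \times \fS_3
\end{equation*}
of index 2 and 3.
The group $H_2$ preserves the two contractions $S \to \P^2$, and $H_3$ preserves the three projections $S \to \P^1$.

\begin{lemma}
\label{lemma:s}
\begin{enumerate}
\item The stabilizer of a point of $T$ embeds into $G/A \cong \ZZ/6$.
Its elements of order $2$ and $3$ act on the tangent space with eigenvalues $(-1,-1)$ and $(\omega,\omega^2)$ respectively.
\item The group $G/A$ acts freely on the sides and on the vertices of the hexagon. The stabilizer of a point of the hexagon lies in $A$.
\item The fixed locus of an involution in $V$ consists of two opposite sides and two opposite vertices.
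The fixed locus of $u$ consists of the six vertices, and $u$ acts by scalars on their tangent spaces.
\item $\Pic(S)^G = \ZZ K_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $A$ acts on $T$ by translations, and $G/A$ acts on the character lattice and on the hexagon by rotations. This gives (1), (2), and (4).
Each side has one of the $s_i$ as a coordinate, and at each vertex there are local coordinates $(s_i,s_j)$ or $(s_i^{-1},s_j^{-1})$. This gives (3).
\end{proof}

\subsection{The cyclic covering}

Let $R_1$ and $R_2$ be projective lines with faithful actions of $\fA_4$ and $\fS_3$.
Normalize the quotient maps $x \colon R_1 \to \P^1$ and $y \colon R_2 \to \P^1$ so that
their ramification indices over $(0,\infty,1)$ are $(3,3,2)$ and $(2,2,3)$ respectively. Then
\begin{equation*}
\CC(R_1)^V = \CC(q), \quad q^3 = x,
\qquad
\CC(R_2)^{\langle u \rangle} = \CC(p), \quad p^2 = y.
\end{equation*}
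Fix a positive integer $m$ divisible by 6 and set $N = m^2 + 1$, so that $N$ is prime to $6m$.
Normalize $R_1 \times R_2$ in the field extension given by
\begin{equation*}
z^N = xy^m.
\end{equation*}
The resulting covering is totally ramified over the curves where $x$ or $y$ is $0$ or $\infty$, and is \'etale elsewhere.
It has cyclic quotient singularities over the intersection points of these curves.
Let $Y = Y_m$ be its minimal resolution. The group $G$ acts on $Y$ fixing $z$.

A curve in $Y$ which is fixed pointwise by a nontrivial element of $G$ is of one of the following three kinds.
\begin{itemize}
\item It lies over $x \in \{0,\infty\}$ or $y \in \{0,\infty\}$. Such a curve is rational.
\item It lies over $x = 1$. Such a curve $\Gamma_1$ is the covering $z^N = y^m$ of $R_2$.
Its inertia group is generated by an involution $t \in V$, and its stabilizer is $\langle t \rangle \times \fS_3$.
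\item It lies over $y = 1$. Such a curve $\Gamma_2$ is the covering $z^N = x$ of $R_1$.
Its inertia group is $\langle u \rangle$, and its stabilizer is $H_2$.
\end{itemize}
The involutions in $V$ and the element $u$ act on $Y$ as reflections, and their fixed loci are unions of curves of the second and third kind respectively.
The quotients of these curves are given by $z^N = p^{2m}$ and $z^N = q^3$, hence
\begin{equation}
\label{eq:rational}
\Gamma_1/\langle u \rangle \cong \P^1, \qquad \Gamma_2/V \cong \P^1.
\end{equation}

\subsection{Stabilizers}

We consider the diagonal action and the orbifold
\begin{equation*}
\cX_0 = [(Y \times S)/G].
\end{equation*}

\begin{lemma}
\label{lemma:stabilizers}
The stabilizers of $\cX_0$ are cyclic of order dividing $6$.
Let $d \in \{2,3,6\}$, and let $\cZ$ be a component of the locus where the order of the stabilizer is divisible by $d$.
Then $\cZ$ is good and has codimension at least~$2$.
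If $d \ne 2$, then $\cZ$ is either a point with a cyclic stabilizer, or a $\mu_n$-gerbe over an orbifold curve with rational coarse space.
\end{lemma}

\begin{proof}
The stabilizer in $A$ of a point of $Y$ is cyclic, so the first claim follows from Lemma~\ref{lemma:s}.
Thus $\cZ = [Z/G_Z]$, where $Z = Z_Y \times Z_S$ is a component of the fixed locus of an element $g$ of order $d$, and $G_Z$ is the stabilizer of $Z$.
Since $g$ is nontrivial on both factors, the codimension is at least~2.

Assume $Z_S$ is a point. If $Z_Y$ is also a point, there is nothing to prove.
If $Z_Y$ is a curve, its inertia group acts faithfully on the conormal bundle, hence is cyclic and central in the stabilizer of the curve.
So $\cZ$ is a $\mu_n$-gerbe over an orbifold curve.
If $Z_Y$ is of the first kind, it is rational. Otherwise $g \in A$, so $Z_S$ is a vertex and is fixed by $A$.
Then $G_Z$ contains $u$ if $Z_Y = \Gamma_1$, and contains $V$ if $Z_Y = \Gamma_2$.
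By~\eqref{eq:rational} the coarse space is rational, and Lemma~\ref{lemma:good}(2) applies.

If $Z_S$ is not a point, then $g \in V$, the curve $Z_S$ is a side of the hexagon, $Z_Y = \Gamma_1$, and $G_Z = \langle g,u \rangle$.
This group acts on $Z_S$ through a torus, so $\cZ$ is a projective bundle over $[\Gamma_1/G_Z]$, which is good by~\eqref{eq:rational}.
\end{proof}

\section{The exceptional collection}
\label{section:collection}

In this section we show that $\cX_0$ is good, and then remove its stabilizers by three rounds of modifications.

\subsection{The quotient stack}

\begin{proposition}
\label{proposition:stack}
The orbifold $\cX_0$ is good.
\end{proposition}

\begin{proof}
The surface $S$ has a full exceptional collection of three blocks~\cite{KN}.
They consist of $\cO_S$, of the three pullbacks of $\cO_{\P^1}(1)$, and of the two pullbacks of $\cO_{\P^2}(1)$.
The group $G$ permutes each block transitively, with stabilizers $G$, $H_3$, and $H_2$.
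To the blocks we associate the triples
\begin{equation*}
(H,n,P) = (G,1,\langle u \rangle), \qquad (H_3,2,\langle u \rangle), \qquad (H_2,3,V).
\end{equation*}
Let $\widetilde H$ be the central extension of $H$ by $\mu_n$ obtained by lifting its action on $\P^{n-1}$ to $\SL_n$.
By~\cite{Ela} the blocks induce a semiorthogonal decomposition of $\bD(\cX_0)$.
Its components are summands of the categories $\bD([Y/\widetilde H])$, so it is enough to show that $[Y/\widetilde H]$ is good.

The subgroup $P$ is normal in $H$ and has order prime to $n$, so it lifts to a normal subgroup of $\widetilde H$.
It acts on $Y$ by reflections in disjoint curves.
Hence $Y' = Y/P$ is smooth, and $[Y/\widetilde H]$ is a root stack over $[Y'/(\widetilde H/P)]$ along the image of the branch curve.
This image is a $\mu_n$-gerbe over an orbifold curve.
Its coarse space is dominated by $\Gamma_2/V$ if $P = \langle u \rangle$, and by $\Gamma_1/\langle u \rangle$ if $P = V$.
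So it is good by~\eqref{eq:rational}.

It remains to consider $[Y'/(\widetilde H/P)]$.
If $P = \langle u \rangle$, the general fiber of $Y' \to R_1$ is the rational curve $z^N = \mathrm{const} \cdot p^{2m}$,
and its unique point over $p = 0$ gives an invariant section.
If $P = V$, the general fiber of $Y' \to R_2$ is the rational curve $z^N = \mathrm{const} \cdot q^3$, and $q = 0$ gives an invariant section.
In an equivariant relative minimal model the two components of any singular fiber are interchanged by the group.
This is impossible in the presence of an invariant section.
Thus $Y'$ is obtained from a Hirzebruch surface with an invariant ruling by blowing up orbits.
The standard exceptional collection on $Y'$ then satisfies the assumption of Lemma~\ref{lemma:good}(1), and we conclude by Lemma~\ref{lemma:good}(4).
\end{proof}

\subsection{The resolution}

By Lemma~\ref{lemma:stabilizers} we can modify $\cX_0$ with $r = 2$ along all components of the locus of stabilizers of even order.
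Denote the result by $\cX_1$. It is good, and by~\eqref{eq:local} its nontrivial stabilizers have order~3.

\begin{lemma}
\label{lemma:x1}
Let $\cZ$ be a component of the locus of nontrivial stabilizers in $\cX_1$.
Then $\cZ$ is good, and the stabilizers along $\cZ$ can be identified with $\mu_3$ so that~\eqref{eq:weights} holds with $r = 3$.
\end{lemma}

\begin{proof}
The stabilizer of a point of $\cZ$ is identified with the subgroup of order~3 in the stabilizer of its image in $\cX_0$.
By Lemma~\ref{lemma:stabilizers}, these subgroups form a constant group scheme along $\cZ$.

If $\cZ$ is not contained in the exceptional divisor, it is the strict transform of a component from Lemma~\ref{lemma:stabilizers} with $d = 3$.
So it is a point or a $\mu_3$-gerbe over an orbifold curve with rational coarse space.
Otherwise, $\cZ$ is the rigidification of the projectivization of a $\mu_3$-eigenbundle of the normal bundle of the center,
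over a component from Lemma~\ref{lemma:stabilizers} with $d = 6$.
In both cases $\cZ$ is good by Lemma~\ref{lemma:good}.

We claim that at each point of $\cZ$ the four weights of $\mu_3$ satisfy the following condition:
\begin{equation}
\label{eq:condition}
\text{either both $1$ and $2$ occur, or at least three weights are nonzero.}
\end{equation}
This gives~\eqref{eq:weights}, after possibly inverting the generator.

First consider a point of $Y \times S$ fixed by an element of order~3, and let $s$ be its image in $S$.
If $s \in T$, the weights on $S$ are $(1,2)$.
Otherwise $s$ is a vertex, the element is $u^{\pm1}$, and the weights are $(0,\epsilon)$ on $Y$ and $(c,c)$ on $S$, with $\epsilon,c \ne 0$.
So~\eqref{eq:condition} holds on $\cX_0$.

Now assume that the stabilizer has order~6. Call an eigencoordinate odd or even according to the action of the involution.
For a suitable choice of eigencoordinates, a point of $\cZ$ over our point is the origin of a chart with coordinates
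\begin{equation*}
x_1^2, \qquad x_j/x_1 \quad (\text{$x_j$ odd, $j \ne 1$}), \qquad x_k \quad (\text{$x_k$ even}),
\end{equation*}
where $x_1$ is odd. Let $w$ be the weight of $x_1$. If $w = 0$, the weights are unchanged.
Assume $w \ne 0$, so that $x_1^2$ has weight $-w$.
If $s \in T$, there is an odd coordinate $x_j$ of weight $-w$, and $x_j/x_1$ has weight $w$.
If $s$ is a vertex, the coordinate on $Y$ of weight $0$ is odd and the one of weight $\epsilon$ is even.
They give two more nonzero weights, $-w$ and $\epsilon$. In both cases~\eqref{eq:condition} holds.
\end{proof}

\begin{theorem}
\label{theorem:collection}
The quotient $(Y_m \times S)/G$ has a projective resolution $X_m$, which is an isomorphism over the locus of free orbits,
such that $\bD(X_m)$ has a full exceptional collection.
\end{theorem}

\begin{proof}
Modify $\cX_1$ with $r = 3$ along all components $\cZ$ from Lemma~\ref{lemma:x1}. The result $\cX_2$ is good by Lemma~\ref{lemma:modification}.
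By~\eqref{eq:local}, its nontrivial stabilizers have order~2 and occur exactly where $e = 0$ and $\xi_i = 0$ for all $i$ with $a_i = 1$.
This locus has codimension at least~2.
Each of its components is the rigidification of a weighted projective bundle, with all weights equal to~2, over some $\cZ$. Hence it is good.

Finally, modify $\cX_2$ with $r = 2$ along this locus.
We obtain a good orbifold with trivial stabilizers, that is, a smooth projective variety $X_m$ with a full exceptional collection.
\end{proof}

\section{The integral Chow motive}
\label{section:motive}

Recall that $\CH_0(X)$ is {\sf universally trivial} if $\deg \colon \CH_0(X_F) \to \ZZ$ is an isomorphism for every field extension $F/\CC$.

\subsection{Zero-cycles}

\begin{proposition}
\label{proposition:coverings}
The varieties $(Y \times S)/H_2$ and $(Y \times S)/H_3$ are stably rational.
Consequently, $\CH_0(X_m)$ is universally trivial.
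\end{proposition}

\begin{proof}
We use the fact that $H^2(H,\CC^*)$ is generated by cup products of characters when $H$ is an elementary abelian group.

We have $\CC(Y)^{H_2} = \CC(p,z)$.
The generic fiber of $(Y \times S)/H_2$ over this field is birational to a Severi--Brauer surface.
Its class comes from $H^2(H_2,\mu_3) = H^2(H_2/V,\mu_3)$.
The field $\CC(Y)^V$ is obtained from $\CC(p,z)$ by adjoining cube roots of $x$ and of an element of $\CC(p)$.
Moreover, $x = z^Np^{-2m}$ is equal to $z$ modulo cubes.
So the class is a cubic symbol $(z,b)$ with $b \in \CC(p)^*$.
The Severi--Brauer surface is stably birational over $\CC(p,z)$ to the variety given by $z = \mathrm{Nm}(\xi)$,
where $\xi$ ranges over the cubic algebra $\CC(p)[\theta]/(\theta^3 - b)$.
Eliminating $z$, we see that the total space is rational.

For $H_3$ set $v = y/z^m$. Then $y = q^{3m}v^N$ and $z = q^3v^m$, so $\CC(Y)^{H_3} = \CC(q,v)$, and $y$ is equal to $v$ modulo squares.
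The map $(s_1,s_2) \colon S \to \P^1 \times \P^1$ is birational and $H_3$-equivariant.
So the generic fiber is birational to a product of two conics.
Their classes come from $H^2(H_3,\mu_2) = H^2(H_3/\langle u \rangle,\mu_2)$.
The field $\CC(Y)^{\langle u \rangle}$ is obtained from $\CC(q,v)$ by adjoining square roots of $v$ and of two elements of $\CC(q)$.
Since the Brauer group of $\CC(q)$ vanishes, the classes are quaternion symbols $(v,b_1)$ and $(v,b_2)$ with $b_i \in \CC(q)^*$.
Thus $(Y \times S)/H_3$ is birational to
\begin{equation*}
\xi_1^2 - b_1\eta_1^2 = v = \xi_2^2 - b_2\eta_2^2.
\end{equation*}
Eliminating $v$, we obtain the cone over a quadric surface over $\CC(q)$. The quadric has a point by Tsen's theorem, so the total space is rational.

The two varieties dominate $X_m$ with degrees~2 and~3.
Therefore the kernel of the degree map on $\CH_0((X_m)_F)$ is killed by~2 and by~3.
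\end{proof}

\subsection{Motives of fourfolds}

\begin{theorem}
\label{theorem:motive}
Let $X$ be a smooth projective fourfold with a full exceptional collection.
If $\CH_0(X)$ is universally trivial, the integral Chow motive of $X$ is of Lefschetz type.
\end{theorem}

\begin{proof}
By~\cite[Theorem~4.1]{Tot} it is enough to show that $\CH^i(X) \to \CH^i(X_F)$ is surjective for all $i$ and all finitely generated extensions $F/\CC$.
For $i = 4$ this holds by assumption.

The exceptional collection remains full over $F$, so $K_0(X) \to K_0(X_F)$ is an isomorphism.
It identifies the filtrations by codimension of support: a relation over $F$ can be spread out and restricted to a general closed point.
Since $\CH^i(X) \to \gr^iK_0(X)$ is surjective, it remains to show that $\CH^i(X_F) \to \gr^iK_0(X_F)$ is injective for $i \le 3$.

Consider the Brown--Gersten--Quillen spectral sequence~\cite[\S7]{Qui}.
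For $i \le 3$ the differentials into $\CH^i(X_F)$ start from $H^0(X_F,\cK_1) = F^*$ and $H^1(X_F,\cK_2)$.
The first group lifts to $K_1(X_F)$. Let us show that so does the second.

By~\cite[Theorem~2.1]{Tot} and its proof there is a decomposition
\begin{equation*}
[\Delta_X] = [\mathrm{pt} \times X] + \sum n_j[Z_j],
\end{equation*}
where no $Z_j$ dominates the second factor.
Choose a prime divisor $D_j \subset X$ which contains the image of $Z_j$ and is smooth at its generic point.
Then $Z_j$ lifts to $X \times \widetilde D_j$ for a suitable resolution $\widetilde D_j$.
The correspondence $\mathrm{pt} \times X$ acts on $H^1(X_F,\cK_2)$ by zero.
The action of $Z_j$ factors through the pushforward from $H^0((\widetilde D_j)_F,\cK_1) = F^*$.
So $H^1(X_F,\cK_2)$ is generated by pairs $(D_j,\lambda)$ with $\lambda \in F^*$.
Such a pair lifts to the element $[\cO_{D_j}] \cdot \lambda \in K_1(X_F)$, hence all the differentials in question vanish.
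\end{proof}

\begin{corollary}
\label{corollary:motive}
The integral Chow motive of $X_m$ is of Lefschetz type.
\end{corollary}

\section{Irrationality}
\label{section:irrationality}

\subsection{The base and the generic fiber}

Set $\KK = \CC(Y)^G = \CC(y,z)$.
Let $B$ be a smooth projective toric compactification of the torus with coordinates $(y,z)$ on which $x$ and $y$ are morphisms to $\P^1$.
The curves $\Delta_1 = \{x = 1\}$ and $\Delta_2 = \{y = 1\}$ on $B$ are smooth and irreducible, and they meet transversally.

\begin{lemma}
\label{lemma:base}
Let $B' \to B$ be a birational morphism from a smooth projective surface, and let $\Delta'_i$ be the strict transform of $\Delta_i$.
Then $mK_{B'} + 2(\Delta'_1 + \Delta'_2)$ is linearly equivalent to an effective divisor.
\end{lemma}

\begin{proof}
Let $i$ and $j$ be the orders of $x$ and $y$ along a boundary divisor $D_\rho$ of $B$.
They are not both zero, and $i + mj \equiv 0 \pmod N$.
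Hence $i^2 + j^2 \equiv (m^2+1)j^2 \equiv 0 \pmod N$, and so $|i| + |j| > m$.
The divisor $2\Delta_1$ is equivalent to the sum of the divisors of zeros and poles of $x$, and similarly for $2\Delta_2$. Therefore
\begin{equation*}
mK_B + 2(\Delta_1 + \Delta_2) \sim \sum_\rho (|i| + |j| - m)D_\rho \ge 0.
\end{equation*}
The pair $(B,\frac2m(\Delta_1 + \Delta_2))$ is canonical, so the claim for $B'$ follows.
\end{proof}

The generic fiber of $X_m \to Y/G$ is the twist $S_\KK$ of $S$ by the Galois extension $\CC(Y)/\KK$.
By Lemma~\ref{lemma:s}(4) its Picard group is generated by the canonical class.

\begin{lemma}
\label{lemma:index}
The degree of every closed point of $S_\KK$ is divisible by $6$.
\end{lemma}

\begin{proof}
A closed point of degree $d$ gives a $G$-equivariant rational map $Y \dashrightarrow \Sym^dS$.
By~\cite[Proposition~A.2]{RY}, an abelian subgroup with a fixed point on the smooth surface $Y$ also has a fixed point on the projective variety $\Sym^dS$.
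That is, it preserves a zero-cycle of degree $d$ on $S$.

The stabilizers of points of $Y$ over $(x,y) = (1,0)$ and $(0,1)$ are isomorphic to $(\ZZ/2)^2$ and $(\ZZ/3)^2$.
Each contains a nontrivial element of $A$ and an element outside $A$, so by Lemma~\ref{lemma:s} it has no fixed points on $S$.
Hence $d$ is divisible by~2 and by~3.
\end{proof}

\begin{lemma}
\label{lemma:fibers}
Let $W$ be a normal projective variety birational to $X_m$, and let $f \colon W \to B'$ be a morphism to a normal model of $\KK$, compatible with the inclusion $\KK \subset \CC(X_m)$.
If $\Delta_i$ is a divisor on $B'$, the fiber of $f$ over its generic point has no geometrically irreducible component of multiplicity one.
\end{lemma}

\begin{proof}
Assume there is such a component. It gives a discrete valuation of $\CC(X_m)$ which restricts to the valuation of $\Delta_i$ on $\KK$, with ramification index one,
and $\CC(\Delta_i)$ is algebraically closed in its residue field.
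Therefore its extensions to $\CC(Y \times S) = \CC(X_m) \otimes_\KK \CC(Y)$ correspond to the curves $\Gamma_i \subset Y$ over $\Delta_i$,
and have the same decomposition and inertia groups as these curves.

The center of such an extension on $Y \times S$ is irreducible.
It is fixed pointwise by the inertia group and is invariant under the decomposition group.
So some component of the fixed locus of the inertia group on $S$ is invariant under the decomposition group.
For $i = 1$ the inertia group lies in $V$, and the decomposition group contains $\tau$.
For $i = 2$ the inertia group is $\langle u \rangle$, and the decomposition group contains $\sigma$.
In both cases this contradicts Lemma~\ref{lemma:s}(2) and (3).
\end{proof}

\subsection{Conic bundle structures}

\begin{theorem}
\label{theorem:conic}
If $m$ is sufficiently large, $X_m$ is not birational to a conic bundle.
\end{theorem}

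\begin{proof}
Assume that $X_m$ is birational to a conic bundle over a projective threefold $Z$. We will bound $m$ by an absolute constant.
Choose a smooth projective variety $W$ with a birational morphism to $X_m$ such that the induced maps to $B$ and $Z$ are regular.

\smallskip
\emph{Step 1: a boundary on $W$.}
Let $H_W$ be a very ample divisor on $W$, let $H_Z$ be the pullback of a very ample divisor on $Z$, and set $M = H_W + kH_Z$.
The generic fiber $W_\KK$ is an iterated blowup of $S_\KK$. Over the algebraic closure of $\KK$ we can write
\begin{equation*}
M|_{W_\KK} \sim -nK_{S_\KK} - \sum m_PE_P,
\end{equation*}
where $E_P$ are the total transforms of the exceptional curves.
The general fiber of $W \to B$ is a surface, so it is not mapped to a point of $Z$. Hence $n \to \infty$ as $k \to \infty$.
On a general fiber of $W \to Z$ the class $K_W$ has degree $-2$, and the degree of $M$ does not depend on $k$.
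We can therefore choose $k$ so that $n \ge 2$ and $K_W + \frac1nM$ is not pseudo-effective.

By Lemma~\ref{lemma:index} the Galois orbit of each point $P$ has at least six elements.
Since $M$ is nef, $6n^2 \ge \sum m_P^2$, and so $m_P \le n$ for all $P$.
Thus the restriction of $K_W + \frac1nM$ to $W_\KK$ is equivalent to the effective exceptional divisor $\sum(1 - m_P/n)E_P$.

Let $\Theta$ be $\frac1n$ times a general member of $|M|$. We have shown that
\begin{enumerate}
\item[(a)] the pair $(W,\Theta)$ is $\frac12$-lc, and $\Theta$ is big on the generic fiber;
\item[(b)] $K_W + \Theta$ has Iitaka dimension zero on the generic fiber;
\item[(c)] $K_W + \Theta$ is not pseudo-effective.
\end{enumerate}

\smallskip
\emph{Step 2: descent to the base.}
By (a), (b), and~\cite{BCHM}, the pair $(W,\Theta)$ has a good minimal model over $B$.
Consider the b-divisor attached to its generic fiber by Theorem~\ref{theorem:cbf}.
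Choose a smooth model $B' \to B$ on which this b-divisor descends to a nef divisor $J$.
We may assume that $(W,\Theta)$ is log smooth over an open subset $U$ common to $B$ and $B'$, and that $B' \setminus U$ is a simple normal crossing divisor.
Replace $W$ by a log resolution which maps to $B'$ and is unchanged over $U$, and replace $\Theta$ by its strict transform.
Properties (a)--(c) are preserved.

Let $(W',\Theta')$ be a good minimal model of $(W,\Theta)$ over $B'$. It is $\frac12$-lc, and there are contractions
\begin{equation*}
W' \xrightarrow{\ f\ } B'' \xrightarrow{\ \nu\ } B',
\qquad
K_{W'} + \Theta' \sim_\QQ f^*(K_{B''} + D'' + \nu^*J),
\end{equation*}
where $\nu$ is birational by~(b), and $D''$ is as in Theorem~\ref{theorem:cbf}. Set $D = \nu_*D''$.
If a prime divisor $P \subset B'$ meets $U$, adding its pullback to $\Theta$ gives a pair which is log canonical over the generic point of $P$.
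This is preserved by the minimal model program over $B'$.
So $D$ is supported on $B' \setminus U$, and its coefficients lie in $[0,1)$.
In particular $(B',\frac12D)$ is canonical, whence
\begin{equation*}
K_{B''} + D'' + \nu^*J \ge \nu^*(K_{B'} + \tfrac12D + J).
\end{equation*}
By (c) the left side is not pseudo-effective. Thus $K_{B'} + \frac12D + J$ is not pseudo-effective.

\smallskip
\emph{Step 3: a curve of bounded degree.}
Add to $J$ a small ample class, and represent the sum by a general effective $\QQ$-divisor $J_1$.
We may assume that $(B',\frac12D + J_1)$ is $\frac12$-lc and that $K_{B'} + \frac12D + J_1$ is still not pseudo-effective.
The minimal model program for this pair ends with a birational morphism $B' \to B_0$ to a Mori fiber space.

If $B_0$ is fibered over a curve, let $C \subset B'$ be a general fiber.
Otherwise $B_0$ is a $\frac12$-lc del Pezzo surface, and such surfaces are bounded~\cite{Ale}.
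In this case let $C$ be the pullback of a general very ample divisor of bounded degree.
In both cases $C$ is a smooth irreducible general member of a base point free linear system.
There is an absolute constant $c_0$ such that
\begin{equation*}
g(C) \le c_0, \qquad -K_{B'} \cdot C \le c_0, \qquad (K_{B'} + \tfrac12D + J_1) \cdot C < 0.
\end{equation*}
It follows that
\begin{equation}
\label{eq:curve}
-K_{B'} \cdot C \ge 1, \qquad D \cdot C \le (D + J) \cdot C \le 2c_0.
\end{equation}

\smallskip
\emph{Step 4: counting degenerate fibers.}
The curve $C$ avoids the finitely many points over which $\nu$ is not an isomorphism, so we regard it as a curve on $B''$.
Let $W_C = f^{-1}(C)$ and $\Theta_C = \Theta'|_{W_C}$.
By Bertini's theorem $(W_C,\Theta_C)$ is a $\frac12$-lc threefold pair, and $\Theta_C$ is big over $C$.
By adjunction, $K_{W_C} + \Theta_C$ is $\QQ$-linearly equivalent to the pullback of a divisor on $C$ of degree
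\begin{equation*}
2g(C) - 2 + (D + J) \cdot C \le 4c_0.
\end{equation*}
By Theorem~\ref{theorem:birkar}, the number of reducible fibers of $W_C \to C$ is at most an absolute constant~$c_1$.

Consider the fiber of $f$ over the generic point of $\Delta'_i$.
Assume first that it is geometrically reducible.
The curve $C$ meets $\Delta'_i$ transversally at general points, and the fibers over these points are reducible. Hence $\Delta'_i \cdot C \le c_1$.
If the fiber is geometrically irreducible, it has multiplicity at least~2 by Lemma~\ref{lemma:fibers}.
Then the coefficient of $\Delta'_i$ in $D$ is at least $\frac12$, and $\Delta'_i \cdot C \le 4c_0$ by~\eqref{eq:curve}.

Finally, Lemma~\ref{lemma:base} and~\eqref{eq:curve} give
\begin{equation*}
m \le -mK_{B'} \cdot C \le 2(\Delta'_1 + \Delta'_2) \cdot C \le 4\max(c_1,4c_0),
\end{equation*}
which is the required bound.
\end{proof}

Since $\P^4$ is birational to a conic bundle, Theorem~\ref{theorem:collection}, Corollary~\ref{corollary:motive}, and Theorem~\ref{theorem:conic} together give the main result.

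\begin{theorem}
\label{theorem:main}
For every sufficiently large integer $m$ divisible by $6$, the smooth projective complex fourfold $X_m$ has the following properties:
\begin{enumerate}
\item $\bD(X_m)$ has a full exceptional collection;
\item the integral Chow motive of $X_m$ is of Lefschetz type;
\item $X_m$ is not birational to a conic bundle; in particular, it is not rational.
\end{enumerate}
\end{theorem}

\end{document}
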